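\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\df}{def}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbf L}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\U}{\mathcal U}
\newcommand{\dd}{\mathfrak d}

\title{Equidistribution of curves in Fano varieties}
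\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth complex Fano variety and $C$ a smooth projective curve. We show that, outside a thin set determined by $X$, the spaces of morphisms $C\to X$ with jet conditions satisfy the motivic Batyrev--Manin--Peyre principle and Faisant's equidistribution principle in the weight topology. Nothing is assumed about the index, the Picard rank or the genus. The result follows from a form of the Cohen--Jones--Segal conjecture: in each fixed degree, the unobstructed part of these spaces eventually has the rational homology of a space of continuous maps.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

The conjectures of Batyrev, Manin and Peyre predict the number and the distribution of the rational points of bounded height on a Fano variety $X$, outside a thin set. Over the function field of a complex curve $C$, these points form the varieties $\Hom^\beta(C,X)$ of morphisms of class $\beta$, and classes in the Grothendieck ring replace cardinalities. Following Bourqui \cite{Bou09} and Peyre \cite{Pey21}, Faisant \cite{Fai25} formulated the expected answer. After normalisation, these classes should tend to a motivic Euler product in the sense of Bilu \cite{Bil23}, and jet conditions at finitely many points should alter only the corresponding factors. The second assertion is his principle of equidistribution.

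Such statements are known for varieties with special structure: toric varieties \cite{Bou09,Fai25}, compactifications of vector groups \cite{Fai23}, and split quintic del Pezzo surfaces \cite{BFG26}. For hypersurfaces, Bilu and Browning \cite{BB25} introduced a motivic circle method. Our starting point is its recent extension by Burel.

\begin{theorem*}[\cite{Bur26}]
In the weight topology, equidistribution holds for every curve $C$ and every smooth hypersurface of degree $d\ge3$ in $\PP^N$ with $N\ge2^d(d-1)$.
\end{theorem*}

Over large finite fields, Hase-Liu \cite{HL26} has made the function field circle method work with quadratically many variables. The conjectures, however, concern all hypersurfaces with $N\ge d$, and indeed all Fano varieties.

There is a parallel question in topology. Segal \cite{Seg79} showed that holomorphic maps of large degree to projective space approximate continuous maps in homology, and Cohen, Jones and Segal \cite{CJS00} asked for which targets this persists. The link with Peyre's constant was observed by Ellenberg and Venkatesh; see \cite[section 7]{BS20}. It has been exploited for quartic del Pezzo surfaces in \cite{DLTT25}.

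For arbitrary Fano varieties, two kinds of results are available. Lehmann, Riedl and Tanimoto \cite{LRT23} classified the large families of non-free curves. In another direction, the method of Taubes \cite{Tau89} and Donaldson \cite{Don93}, in which many bubbles absorb a failure of holomorphy, has been applied to rationally connected targets \cite{Gou12,DGX26,HW26}. That method increases the class by an amount that depends on the given family. It therefore does not describe $\Hom^\beta(C,X)$ for a given $\beta$, which is what we do here.

\subsection{Our framework}

Let $X$ be a smooth complex Fano variety of dimension $n$ and Picard rank $\rho$. Let $C$ be a smooth projective curve of genus $g$, let $S\subset C$ be a finite subscheme of degree $l$ and support $|S|$, and let $W\subset\Hom(S,X)$ be constructible. For $\beta\in\Pic(X)^\vee$, let $\Hom^\beta(C,X|W)$ be the space of morphisms of class $\beta$ with $f|_S\in W$. Its topological counterpart $\Map^\beta(C,X|W)$ consists of the pairs $(u,\phi)$, where $u:C\to X$ is continuous of class $\beta$, and $\phi\in W$ agrees with $u$ on $|S|$.

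We write $\beta\to\infty$, or say that $\beta$ is \emph{large}, when $\beta$ lies in $\Eff(X)^\vee$ and moves arbitrarily far from its boundary.

Given a connected finite \'etale Galois cover $\tilde U\to U$ of a dense open subset of $X$, put
\[
\Hom^\beta(C,X|W)^*=\{f\in\Hom^\beta(C,X|W)\ :\ C\times_X\tilde U\text{ is non-empty and connected}\}.
\]
The discarded morphisms form a thin subset of $X(\C(C))$. Let $\Hom^\beta(C,X|W)^\circ$ be the open subset of $\Hom^\beta(C,X|W)^*$ where $H^1(f^*T_X(-S))=0$.

We denote by $\LL$ the class of the affine line. The weight of a class in the localised Grothendieck ring is the top weight of its Hodge realisation. This defines the weight topology used in \cite{BB25,Bur26}. Homology always has rational coefficients.

\subsection{Results}

\begin{theoremintro}[Homological stability]\label{thmA}
For every smooth complex Fano variety $X$ there is a cover $\tilde U\to U$ with the following property. Fix $C$, $S$, a smooth locally closed $W\subset\Hom(S,X)$ and $i\ge0$. Then for large $\beta$ the natural map
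\[
H_i\big(\Hom^\beta(C,X|W)^\circ\big)\longrightarrow H_i\big(\Map^\beta(C,X|W)\big)
\]
is an isomorphism. This remains true if $U$ is shrunk or the cover is enlarged.
\end{theoremintro}

\begin{theoremintro}[Equidistribution of curves in Fano varieties]\label{thmB}
With the same cover, for all $C$, $S$ and constructible $W$, the class
\[
\LL^{K_X\cdot\beta+n(g-1)}\,\big[\Hom^\beta(C,X|W)^*\big]
\]
converges in the weight topology, as $\beta\to\infty$, to
\[
|\Br X|\left(\frac{[J(C)]\LL^{-g}}{1-\LL^{-1}}\right)^{\rho}
\prod_{p\in C\smallsetminus|S|}\left((1-\LL^{-1})^\rho\frac{[X]}{\LL^n}\right)
\cdot(1-\LL^{-1})^{\rho\#|S|}\frac{[W]}{\LL^{nl}} .
\]
\end{theoremintro}

\begin{corollaryintro}\label{corC}
If $W$ is irreducible and locally closed, and $\beta$ is large, then $\Hom^\beta(C,X|W)^*$ has exactly $|\Br X|$ irreducible components, all of the expected dimension.
\end{corollaryintro}

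In particular, Burel's formula holds outside a thin set for every smooth Fano hypersurface of dimension at least three. Removing a closed subset of $X$ would not suffice. On a hypersurface of degree $N-1\ge3$ in $\PP^N$, the multiple covers of lines form an additional dominant family of the expected dimension. We obtain no rate of convergence, and we make no claim about the dimension topology or about finite fields.

\subsection{Structure of the paper}

Attaching rational tails makes the homology of the spaces of morphisms into a module over a polynomial ring (section \ref{s2}). In section \ref{s3} we invert the tails and obtain the homology of the space of continuous maps. This implements the idea of Taubes and Donaldson with the Riemann--Hilbert type of gluing used in Oka theory.

Section \ref{s4} is the core of the paper: it shows that the module is finitely generated. A Lefschetz theorem pushes any cycle towards curves with many large bubbles. An integrality argument in the style of Chebyshev degenerates each bubble to a multiple cover of a curve of bounded degree, and such a cover sheds a tail. A holomorphic motion of the moduli space transfers these operations from the bubble to the curve. We conclude with a Koszul complex, as in \cite{EVW16}. Section \ref{s5} removes the thin set and proves the results above.

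\section{Preliminaries}\label{s2}

\subsection{Birational geometry}\label{ss:bir}

We use the deformation theory of curves from \cite{Kol96}, the minimal model program of \cite{BCHM}, the boundedness of $\epsilon$-lc Fano varieties \cite{Bir21}, and the following two results.

\begin{enumerate}
\item[(P)] Let $\pi:\Y\to C$ be a fibration with $\Y$ smooth projective, $(\Y,\Delta)$ klt and $q\Delta$ integral. Then $\pi_*\mathcal O(q(K_{\Y/C}+\Delta))$ is nef \cite[theorem 4.13]{Cam04}. Suppose that on a general fibre $\Delta$ is big and $K+\Delta$ is pseudo-effective. Then $K_{\Y/C}+\Delta$ is pseudo-effective, by the non-vanishing theorem of \cite{BCHM}.
\item[(X)] The smooth locus of a klt Fano variety contains a free rational curve \cite[theorem 1.1]{Xu26}.
\end{enumerate}
Statement (X) is the only input that we take from a recent preprint.

\begin{lemma}\label{mmp}
\begin{enumerate}
\item The classes of free rational curves on $X$ span a dense subcone of $\Eff(X)^\vee$.
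\item Given $n$ and $r>0$, there is a rational number $r'\in(r/2,r)$ with the following property. Let $F$ be smooth projective of dimension at most $n$, let $D$ be a reduced simple normal crossing divisor, and let $H$ be big and base point free. If $K_F+rH$ is pseudo-effective and $K_F+\frac12D+r'H$ is not, then $F\smallsetminus D$ contains a free rational curve.
\end{enumerate}
\end{lemma}

\begin{proof}
When a minimal model program ends with a Mori fibre space, (X) gives a free rational curve in the smooth locus of a general fibre $\Phi$. A general deformation avoids any subset of codimension two, so it lifts to the original variety and misses the contracted divisors. Running the program for a divisor on $X$ which is not pseudo-effective proves the first statement.

For the second, run it for $K_F+\frac12D+r'H$. Then $\Phi$ is a $\frac12$-lc Fano variety on which $K+\frac12D+aH\equiv0$ for some $a>r'$. By boundedness, the smooth locus of $\Phi$ contains a covering family of complete curves of bounded anticanonical degree. Intersecting with these shows that $a$ lies in a finite set depending only on $n$ and $r$. If $r'$ is close to $r$, then $a\ge r$. Since $K+rH$ is pseudo-effective on $\Phi$, the divisor $D$ does not meet $\Phi$.
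\end{proof}

\subsection{Non-free morphisms}\label{ss:free}

If $H^0(f^*T_X)$ surjects onto the fibres at distinct points $p_1,\dots,p_t$, then $f^*T_X$ contains $\mathcal O(p_2+\dots+p_t)^{\oplus n}$. Hence
\begin{equation}\label{h1}
H^1(f^*T_X(-\mathfrak e))=0\qquad\text{whenever } t\ge\deg\mathfrak e+2g .
\end{equation}

Put $L=-K_X$, and compute canonical classes of subvarieties on resolutions. By \cite{HJ17}, \cite[section 4]{LT17} and \cite[section 4]{LST22}, there are a proper closed subset $V\subset X$ and finitely many families of subvarieties $\mathcal F_\iota\to T_\iota\subset\operatorname{Hilb}X$, with $\mathcal F_\iota\to X$ dominant and generically finite, such that every positive-dimensional subvariety $F\not\subset V$ has these properties: $K_F+L$ is pseudo-effective, and $F$ belongs to one of the families if $\kappa(K_F+L)=0$. By \cite[theorem 1.4]{HX15} there is a fixed $q$ such that $h^0(q(K_F+L))\ge2$ whenever $\kappa(K_F+L)>0$.

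Choose a Galois cover $\tilde U_0\to U_0\subset X\smallsetminus V$ dominating all the $\mathcal F_\iota$, with $U_0$ so small that it meets only general members of these families. The next result is a variant of those of \cite{LRT23}.

\begin{proposition}\label{nonfree}
Fix a divisor $\mathfrak e\ge0$ on $C$ and $c\ge0$. For large $\beta$, the morphisms $f$ of class $\beta$ with $C\times_X\tilde U_0$ non-empty and connected, and $H^1(f^*T_X(-\mathfrak e))\ne0$, form a set of dimension less than $L\cdot\beta-c$.
\end{proposition}

\begin{proof}
Let $G$ be an irreducible family of such morphisms with $\dim G\ge L\cdot\beta-c$. We bound the distance from $\beta$ to the boundary. Let $\delta_t$ be the increase in the dimension of the image of $G$ when we pass from evaluation at $t$ general points to evaluation at $t+1$. This sequence is non-increasing, and $\delta_t<n$ for $t\ge\deg\mathfrak e+2g$ by \eqref{h1}. So there is a $t$, as large as we need but bounded independently of $G$, with $\delta_t=\delta_{t^2}<n$.

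Let $G'$ be a component of a general fibre of evaluation at $t$ points. Its graphs sweep out a subvariety of $C\times X$ with general fibre $F\subsetneq X$. Let $\Y$ be a resolution of it. A general $f\in G'$ is a section of $\Y$ whose normal bundle is generically generated by global sections. Thus $\dim G'\le-K_{\Y/C}\cdot f+n$, and
\begin{equation}\label{adj}
(K_{\Y/C}+L)\cdot f\le c+nt+n .
\end{equation}
We may assume $\dim F>0$, since otherwise $L\cdot\beta$ is bounded.

Suppose that $\kappa(K_F+L)>0$. By (P), the direct image of $q(K_{\Y/C}+L)$ becomes globally generated after a twist of degree $2g+1$. This gives a rational function on $\Y$, non-constant on $F$, whose restriction to $f$ has degree $O(c+t)$. Functions of this degree on $C$ depend on $O(c+t)$ parameters. But these restrictions take independent values at $t^2-t$ points, which is absurd for large $t$.

So $F$ belongs to some $\mathcal F_\iota$, and $f$ lifts to $\mathcal F_\iota$. The connectedness assumption forces $\mathcal F_\iota\to X$ to be birational. Let $\pi:X'\to X$ be a resolution of $\mathcal F_\iota$; we may assume that $\Y$ maps to it. Let $E\ge0$ be exceptional with $-E$ relatively ample, and let $A$ be the pull-back of a general very ample divisor on $T_\iota$. For a fixed small $\epsilon$, the divisor $L'=\pi^*L-\epsilon E-\epsilon^2A$ is ample, and $K_F+L'|_F=(K_{X'/X}-\epsilon E)|_F$ is effective. By (P), $(K_{\Y/C}+L')\cdot f\ge0$. Together with \eqref{adj}, this bounds $E\cdot f$ and $A\cdot f$. It therefore bounds the degree of the non-zero effective divisor $\pi_*A$ on $\beta$.
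\end{proof}

\subsection{Marked morphisms and tails}\label{ss:tails}

We need slightly more general targets. Let $Y\subset\PP^N$ be smooth projective of dimension $n$, with hyperplane class $H$. Let $r>0$ be such that $K_Y+rH$ is $\Q$-linearly equivalent to an effective divisor. The \emph{defect} of a curve class is $\df\beta=(K_Y+rH)\cdot\beta$. For $Y=X$ we take $H=-K_X/r$, so that all defects vanish.

Let $W\subset\Hom(S,Y)$ be a smooth connected locally closed subvariety. Put $k_1=2g+l$, and choose distinct points $p_1,\dots,p_k\notin S$ with $k>k_1$. All these data are defined over a countable algebraically closed field. Let $(x_1,\dots,x_k)$ be a generic point of $Y^k$ over that field. Curves through $x_j$ have non-negative defect, and are free if they are rational. We identify a small neighbourhood $B_j$ of $x_j$ with a ball centred at $0\in\C^n$. Put
\[
\M_\beta=\{f\in\Hom^\beta(C,Y|W):f(p_j)=x_j\text{ for all }j\},\qquad\M=\bigsqcup_\beta\M_\beta ,
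\]
and let $\Map$ be the corresponding space of continuous maps. By generic smoothness, evaluation at the $p_j$ is surjective on tangent spaces at every $f\in\M$. By \eqref{h1}, $H^1(f^*T_Y(-S))=0$. So $\M_\beta$ is cut out transversally, and is smooth of dimension $-K_Y\cdot\beta+O(1)$.

Let $\mathcal K\supset\M$ be the stack of stable maps obtained by attaching to a member of $\M$ trees of free or constant rational curves, away from $S$ and the $p_j$. It is smooth with normal crossing boundary. Its real oriented blow-up $\M^+$, whose points carry a smoothing direction at each node, is a manifold with corners and is homotopy equivalent to $\M$. We fix a nowhere vanishing vector field on $C\smallsetminus\{p_j\}$, so that a parametrisation of a tail determines such a direction.

Let $\Pi_j$ be the set of components of the space of non-constant maps $(\PP^1,0)\to(Y,x_j)$. We call its elements \emph{tails} as well. Gluing makes $\Pi_j$ a commutative semigroup. Over any compact subset of $\M$ we can attach a small deformation of a member of $\gamma\in\Pi_j$ at a point close to $p_j$. This defines commuting actions of the $\Pi_j$ on $H_*(\M)$. The map $H_*(\M)\to H_*(\Map)$ is equivariant, where a tail acts on $\Map$ by inserting a sphere. The latter action is invertible.

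\section{Gluing along circles}\label{s3}

\subsection{Analytic tools}\label{ss:tools}

We use two standard principles.

\emph{Approximation.} Consider a compact family of continuous maps from a finite piecewise analytic graph in $C$ to a smooth quasi-projective variety. It can be approximated by maps that are holomorphic near the graph and have prescribed jets at finitely many points. A subfamily that is already holomorphic need not be changed. Indeed, by Jouanolou's device we may replace the target by an affine variety, which is a holomorphic retract of an open subset of some $\C^q$. We then use Mergelyan's theorem and a partition of unity in the parameter. Similarly, lifts of real analytic loops through a holomorphic submersion can be approximated, in families, by real analytic lifts.

\emph{Matching.} Cover a compact Riemann surface by bordered pieces that overlap in collars. On each piece take a manifold of holomorphic maps of a fixed Sobolev class. Suppose that the matching equations on the collars depend on an integer $m$ and converge in $C^1$ as $m\to\infty$. Take a compact family of solutions of the limit equations at which the linearisation is surjective. By the implicit function theorem, for large $m$ it perturbs to a continuous family of exact solutions. No change is made where it was already exact.

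\begin{lemma}\label{loops}
Let $G\to V$ be a smooth surjection of smooth irreducible varieties with irreducible generic fibre, and let $V^\circ\subset V$ be a dense Zariski open set over which it is a fibre bundle.
\begin{enumerate}
\item A real analytic loop in $V$ lifts to $G$, with any prescribed value at a point of the loop lying in $V^\circ$.
\item Let $\ell:S^1\times[0,1]\to V$ be continuous. Suppose that $\ell^{-1}(V\smallsetminus V^\circ)$ lies in the interior of finitely many disjoint interior discs, over each of which $\ell$ lifts. Then every lift over $S^1\times0$ extends.
\end{enumerate}
\end{lemma}

\begin{proof}
Paths in $V^\circ$ lift with prescribed ends, since the fibres are connected. A loop as in the first statement leaves $V^\circ$ at finitely many points, near which we use local sections. For the second statement, join the discs to $S^1\times0$ by disjoint arcs and lift over these. The annulus retracts onto the resulting set, and the rest of it maps to $V^\circ$.
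\end{proof}

\subsection{Splitting off a tail}

Let $\Z\to\PP^1$ be a smooth quasi-projective morphism, and let $y$ be a point over $\infty$. Let $G$ be a connected component of the variety of sections through $y$ with ample normal bundle. The evaluation map $G\times\mathbb A^1\to\Z$ is smooth. Normalising $\Z$ in the function field of the source, we factor it as
\[
G\times\mathbb A^1\longrightarrow\U\longrightarrow\Z ,
\]
where the first map is a smooth surjection with irreducible generic fibre and the second is \'etale. Suppose that a fibre of $\U\to\mathbb A^1$ contains a free rational curve $R$.

A section is \emph{free} if its normal bundle is globally generated. We say that a polynomial $P$ \emph{splits off} $R$ if the sections $\sigma\circ P$ of $P^*\Z$, for $\sigma\in G$, can be deformed through free sections passing through $y$ to a free section with one tail attached. The tail is required to be the image of a free deformation of $R$.

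\begin{proposition}\label{split}
Some polynomial $P_0$ with $P_0(0)=0$ splits off $R$. If $P_0$ has this property and has degree $m_0$, then for every $m>m_0$ the same is true of all $P$ in a non-empty open subset of $w^m+w\C[w]_{<m_0}$.
\end{proposition}

\begin{proof}
Let $\U^\circ$ be as in lemma \ref{loops}. Choose $\sigma\in G$ and $c>0$ general. The lift of $\sigma$ to $\U$ then maps the circle $|\zeta|=c$ into $\U^\circ$, and deformations of $R$ pass through its values at all points $q$ near $c$. Attach such a curve at $q$ and smooth the node with parameter $t$. This gives free sections $\sigma_{q,t}$ of $\Z$, which lift to $\U$ over a large disc.

Follow this path: with $q>c$ real, raise $t$ from $0$ to a small $t_0$; move $q$ across the circle; lower $t$ to $0$. Restriction to $|\zeta|=c$ gives a homotopy of loops in $\U$. It stays close to the initial loop except near the crossing. There, in the coordinate $(\zeta-q)/t_0$, it is close to the tail, which leaves $\U^\circ$ at finitely many points. By lemma \ref{loops} and approximation, we obtain along the path holomorphic maps $w\mapsto\tau_w\in G$, defined on a thin annulus $A$ around $|w|=1$, such that
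\[
\tau_w(cw)=\sigma_{q,t}(cw) .
\]
At the start of the path, $\tau_w=\sigma$.

Put $P_0=w^{m_0}+cw$, and consider the three pieces
\[
\sigma_{q,t}(P_0(w))\ \text{ inside},\qquad\tau_w(P_0(w))\ \text{ on }A,\qquad\sigma(P_0(w))\ \text{ outside}.
\]
As $m_0\to\infty$, $P_0(w)$ tends to $cw$ on the inner collar and to $\infty$ on the outer one, so the pieces match in the limit. We perturb each piece by letting its section vary holomorphically with $w$. The condition of passing through $y$ is kept only at $w=\infty$, and for $t=0$ the tail stays attached over $q$.

The linearisation is surjective. A mismatch on a collar is the sum of a part that extends to the adjacent disc and a part that extends to $A$. The first is absorbed by the piece on that disc. The second is absorbed by $\tau_w$, because a section with ample normal bundle can be moved independently at $cw$ and at $\infty$. Matching therefore gives, for large $m_0$, a path from $\sigma\circ P_0$ to a section with one tail. Its members are free, since the same argument lets us vary their value at $\infty$.

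For the second statement, let $\epsilon\to0$ in $P_0+\epsilon w^m$. The limit is the stable map to $\PP^1$ made of $P_0$ and $m-m_0$ components of degree one, joined over $\infty$. Lift it to $\Z$ by using the given path on the first component and $\sigma$ on the others. The relative tangent bundle is globally generated on every component. So the whole path deforms to small $\epsilon$, and to nearby polynomials. Finally rescale $w$.
\end{proof}

\subsection{Stable homology}

In this subsection $Y=X$. A \emph{family} is a component of the variety of free maps $\PP^1\to X$. Each tail belongs to a family, and monodromy permutes transitively the tails at $x_1$ of a given family. Call a tail \emph{invariant} if it is alone in its family. The product of all the tails of a family is invariant, and so are products of invariant tails. Call a tail \emph{complete} if it is invariant and the very free members of its family cover $X$.

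\begin{lemma}\label{complete}
Let $\gamma\in\Pi_1$ be invariant, with class in the interior of $\Eff(X)^\vee$. Then all high powers of $\gamma$ are complete. Moreover, any given cover $\tilde U\to U$ has connected pull-back to their general members.
\end{lemma}

\begin{proof}
Let $G$ be the family of $\gamma$. If we attach a member of $G$ at a general point of a member of $\gamma^q$ and smooth, we land in $\gamma^{q+1}$. This is seen by sliding the tail to $x_1$.

The curves of $\gamma^q$ sweep out an irreducible variety $V(x_1)$, independent of $q$ for large $q$. By the preceding remark, $V(x)\subset V(x_1)$ for very general $x\in V(x_1)$, and equality follows. So these varieties are the fibres of a rational map that contracts the general member of $G$. This member avoids the indeterminacy locus, and it meets every divisor because its class is interior. Hence $V(x_1)=X$, and $\gamma^q$ has very free members.

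Let $X_q\to X$ be the finite part of the Stein factorisation of $\gamma^q\times\PP^1\to X$. The same remark gives maps $X_q\to X_{q+1}$, so $X_q=X'$ for large $q$. It also shows that a general member of $G$ through a general point lifts to $X'$ through every preimage of that point. This curve meets every branch divisor transversally, so $X'\to X$ is \'etale. Thus $X'=X$, as $X$ is simply connected. The assertion on covers follows: the evaluation map cannot factor through an intermediate cover.

Now apply proposition \ref{split} to $\Z=\PP^1\times X$ and the very free members of $\gamma^{2q}$, based at $\infty$. Here $\U=\mathbb A^1\times V$ with $V$ open in $X$. The set $V$ contains $x_1$, as double covers show, and therefore meets every divisor. So it contains the general member $R$ of any family. A pull-back of degree $m$ lies in $\gamma^{2qm}$. Hence every family has a tail that divides a power of $\gamma$.

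Every point of $X$ lies on a very free curve. Attaching the complementary factor and smoothing, we see that it lies on a very free member of the family of some power of $\gamma$. The open sets covered in this way increase with the power, so they are eventually equal to $X$.
\end{proof}

\begin{theorem}\label{stable}
If $\gamma\in\Pi_1$ is complete, then $H_*(\M)[\gamma^{-1}]\to H_*(\Map)$ is an isomorphism.
\end{theorem}

\begin{proof}
Let $(u_s)_{s\in\Sigma}$ be a family in $\Map$ over a finite complex, lying in $\M$ over a subcomplex $\Sigma_0$. We show that, after attaching enough copies of $\gamma$, it is homotopic relative to $\Sigma_0$ to a family in $\M^+$. Then $\gamma$ is locally nilpotent on $H_*(\Map,\M)$, which proves the theorem.

\emph{Step 1: paths of loops.} Choose a graph containing $S$ and the $p_j$ whose complement is a disc. By approximation we may assume that $u_s$ is holomorphic, with the required jets, near the complement of a coordinate disc $|z|<1$. We may also assume that $z=1$ is joined to $p_1$ by a short arc which all $u_s$ map close to $x_1$. Approximate the loops $u_s(1+(1-\tau)(z-1))$, for $\tau\in[0,1]$, by maps $\ell_{s,\tau}$ holomorphic near $|z|=1$. We make no change if $\tau\in\{0,1\}$ or $s\in\Sigma_0$.

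Up to homotopy, $u_s$ now consists of a holomorphic outer part, this path of loops, and a holomorphic cap. For $s\in\Sigma_0$ every $\ell_{s,\tau}$ has a holomorphic cap. Attach a collar to $\Sigma_0$ and stop the path earlier and earlier along it. We may thus assume that the path is constant, and $u_s\in\M$, near $\Sigma_0$. All the points $\ell_{s,\tau}(1)$ lie close to $x_1$.

\emph{Step 2: seams.} Let $G$ be the very free part of the family of $\gamma$, and put $\chi_m(z)=1/(1+z^m)$. Given a holomorphic map $z\mapsto\sigma_z\in G$ near a circle $|z|=\varrho$ and a number $\eta\ge0$, we call
\[
z\longmapsto\sigma_z\big(\eta\,\chi_m(z/\varrho)\big)
\]
a \emph{seam}. As $m\to\infty$ it tends to $\sigma_z(0)$ outside the circle and to $\sigma_z(\eta)$ inside. As $\eta\to0$ it degenerates to $\sigma_z(0)$ with $m$ tails attached. Using $1-\chi_m$ instead gives a \emph{reversed seam}.

By lemma \ref{loops}, each $\ell_{s,\tau}$ lifts to $G$ under evaluation at $0$. We take the lift close at $z=1$ to a fixed section of $G$ over $B_1$. By compactness, these lifts are provided by finitely many holomorphic local sections of $G\to X$, depending holomorphically on $z$ in a common annulus $A$.

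Fix a small $\eta$. Subdivide $[0,1]$ finely, and on each subinterval use a fine partition of unity on $\Sigma$. This gives continuous functions $0=\tau_0\le\dots\le\tau_q=1$ on $\Sigma$. Each difference $\tau_a-\tau_{a-1}$ is small and supported in a small open set $\Sigma_a$, over which a single local section lifts $\ell_{s,\tau_{a-1}}$ to some $\sigma$.

We realise the $a$-th step by a seam with data $\sigma$, followed by a reversed seam with data $\sigma'$, where $\sigma'_z(\eta)=\sigma_z(\eta)$ and $\sigma'_z(0)=\ell_{s,\tau_a}(z)$. Such a $\sigma'$ exists near $\sigma$ because $G\to X^2$ is a submersion and $A$ is Stein. We take $\sigma'=\sigma$ when $\tau_a=\tau_{a-1}$. Outside the support of $\tau_a-\tau_{a-1}$, but within $\Sigma_a$, we lower $\eta$ to $0$. We omit the steps for which $\Sigma_a$ meets $\Sigma_0$, since the path is constant there. The seams are placed in order on concentric circles in $A$.

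All pieces match for $m=\infty$. If no seam has $\eta>0$, the linearisation is surjective because $\M$ is cut out transversally. Otherwise, cut along such a seam. Its two sides are bordered surfaces, on which every Cousin problem is solvable, and the seam absorbs arbitrary variations of its two ends. So for large $m$ we obtain exact maps $F_s$, with $F_s=u_s$ on $\Sigma_0$.

\emph{Step 3: the tails.} Near the boundary of $\Sigma_a$ the $a$-th step has degenerated to $2m$ tails, and there we carry them to $p_1$. They first move along their circles, using the local section, to the sector $|\arg z|<\pi/2m$. In this sector $|\chi_m|\le1$ and $|1-\chi_m|\le1$, so $F_s$ stays in $B_1$. The tails can therefore travel outwards using the fixed section over $B_1$, and then along the arc to $p_1$. Nested tracks keep the tails of different seams apart.

We obtain a continuous family in $\M^+$, which over $\Sigma_0$ is $u_s$ with copies of $\gamma$ attached. Topologically, $\chi_m$ is homotopic to a real cut-off function with $m$ spheres attached. Make this replacement in every seam, and carry all the spheres to $p_1$ in the same way. What remains is uniformly close to the map of step 1, since $\eta$ and the steps are small. This gives the required homotopy.
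\end{proof}

\section{Finite generation}\label{s4}

We return to a general target $Y$ as in subsection \ref{ss:tails}.

\begin{theorem}\label{fg}
Fix $i$ and $c$, and let $k>(i+1)k_1+2i+1$. The quotient module $\bigoplus_{\df\beta\le c}H_i(\M_\beta)$ of $H_i(\M)$ is finitely generated over the polynomial ring on finitely many tails.
\end{theorem}

\subsection{Bubbles}

Put $e=H\cdot\beta$. Let $H_0,\dots,H_N$ be the coordinate hyperplanes; we may assume that they miss the $x_j$. Choose a local coordinate $w_j$ at $p_j$, and extend $1/w_j$ continuously to $C\smallsetminus p_j$. For a \emph{scale} $\lambda_j>0$ put $z_j=\lambda_j/w_j$. The $j$-th \emph{bubble} of $f\in\M_\beta$ is the tuple of polynomials
\[
b_j(f)=\Big(x_{j,\iota}\prod_{\xi\in f^*H_\iota}(z-z_j(\xi))\Big)_{0\le\iota\le N}.
\]
The \emph{natural scale} is the one for which the largest root has modulus $1$. For all $v$ beyond a fixed $v_0$, choose a regular function $y_v$ on $C\smallsetminus p_j$ with leading term $w_j^{-v}$, vanishing on $S$ and at the other marked points. Then $\lambda_j^vy_v\to z_j^v$ as $\lambda_j\to0$.

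Drop the index $j$. Let $Q_e$ be the affine variety of polynomial maps $b=xz^e+\cdots$ from $\C$ to the cone $\hat Y$. Let $\C^*$ act by multiplying all roots by $\lambda$. The coordinates then have weights $1,\dots,e$, each repeated $N+1$ times. Write $b=z^vh\bar b$, with $h$ monic, $h(0)\ne0$, and $\bar b$ nowhere zero. Thus $\bar b$ is a rational curve through $x$, possibly constant.

Let $Z_e\subset Q_e$ be defined by this condition: if $q$ is a root of $h$ of multiplicity $\mu$, then $\bar b(q)$ lies on a rational curve of degree at most $\mu$. If $\lambda_j\to0$ and $b_j(f)\to b$, then $f$ converges to $\bar b$ in the coordinate $z_j$, away from $0$ and the roots of $h$. Compactness for stable maps then shows that $b\in Z_e$.

The rational curves of degree less than $2/r$ sweep out a closed set which misses $x$. So, for fixed $\bar b$, only the roots of $h$ of multiplicity at least $2/r$ can move. The stratum of $Z_e$ on which $\deg h$ and the class of $\bar b$ are fixed therefore has dimension at most
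\begin{equation}\label{strat}
r\deg\bar b-\df\bar b+\tfrac r2\deg h .
\end{equation}

\begin{proposition}\label{lef}
Fix $i$, $k$ and a bound on $\df\beta$. There is a constant $c_1$ with the following property. Let $e=e_1+\dots+e_k$ with all $e_j\ge c_1$. Then there are compact sets $K_j\subset Z_e$, on which $\deg\bar b\ge e_j-c_1$ and $\df\bar b\le c_1$, such that every class in $H_i(\M_\beta)$ is carried by maps whose natural scales are arbitrarily small and whose bubbles are arbitrarily close to the $K_j$.
\end{proposition}

\begin{proof}
Write $\dim\M_\beta=m_1+\dots+m_k$ with $m_j=re_j+O(1)$. Fix $j$, and give weight $v$ to the functions $\sum_{\xi\in f^*H_\iota}y_v(\xi)$, for $v_0\le v<v_0+e$. After rescaling, they tend to power sums of the roots of the bubble, and $e$ consecutive power sums vanish only if all the roots do. So their weighted size, when large, is comparable to the inverse of the natural scale. It follows that they define a finite map on each $\operatorname{Sym}^e(C\smallsetminus p_j)$, and a quasi-finite map on $\M_\beta$.

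Let $\varphi_{j,1},\dots,\varphi_{j,m_j}$ be general polynomials in these functions, of very large and divisible weighted degree. Being constant on a curve imposes many conditions on such a polynomial, so each of them lowers the largest fibre dimension by one. Taking all $j$ together, we get a quasi-finite map $\pi:\M_\beta\to\prod\PP^{m_j}$. Let $\Theta_j\cong\PP^i$ be the subspace at infinity on which the first $m_j-i-1$ of the $\varphi_{j,a}$ vanish.

The complex $\mathcal F=R\pi_*\Q$ lies in perverse degrees at least $\sum m_j$ \cite[4.2.4]{BBD}. Fix a non-empty set $J$ of indices. The direct image of $\mathcal F$ on $\prod_J\PP^{m_j}$ lies in perverse degrees at least $\sum_Jm_j$. Each $\PP^{m_j}\smallsetminus\Theta_j$ is covered by $m_j-i$ affine open sets. By Artin vanishing, the compactly supported cohomology over $\prod_J(\PP^{m_j}\smallsetminus\Theta_j)$ vanishes below degree $|J|(i+1)$. By Mayer--Vietoris, it vanishes in degree $i$ over the complement of $\Theta=\prod\Theta_j$. Hence $H_i(\M_\beta)$ is carried by the preimage of any neighbourhood of $\Theta$.

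If $\pi(f)$ tends to $\Theta$, then all natural scales tend to $0$. Let $K_j$ be the set of limits of the $j$-th bubble along such sequences. A limit $b_j$ is not the vertex, and it is annihilated by $m_j-i-1$ general forms. So its stratum has dimension at least $m_j-i$, and \eqref{strat} gives
\[
r\deg\bar b_j-\df\bar b_j+\tfrac r2\deg h_j\ge re_j-O(1).
\]
Also $\sum_j(\deg\bar b_j+\deg h_j)\le e$. Adding the inequalities bounds all $\df\bar b_j$ and $\deg h_j$, and the result follows.
\end{proof}

\subsection{Multiple covers}

Let $\Lambda$ denote the von Mangoldt function.

\begin{lemma}\label{cheb}
Let $\C^*$ act on an affine space with positive weights $\omega_1\le\omega_2\le\cdots$. Let $V$ be an invariant irreducible closed subvariety of dimension $D$, and let $D_m$ be the dimension of the locus in $V$ fixed by the $m$-th roots of unity. Then
\[
\sum_m\Lambda(m)D_m\ \ge\ \log\frac{\omega_1\cdots\omega_D}{\deg V}.
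\]
\end{lemma}

\begin{proof}
Let $\mu>0$ be the limit at $T=1$ of $(1-T)^D$ times the weighted Hilbert series of $V$. Pass to the initial ideal for a term order refining the ordinary degree. Its top-dimensional components are coordinate planes whose multiplicities add up to $\deg V$. Hence $\mu\le\deg V/(\omega_1\cdots\omega_D)$.

For any homogeneous system of parameters, $\mu$ is an integer divided by the product of their degrees. Fix a prime $\ell$. The locus fixed by the $\ell^a$-th roots of unity is the base locus of the forms of a suitable degree not divisible by $\ell^a$. So we can choose the first $D-D_\ell$ parameters of degree prime to $\ell$, the next $D_\ell-D_{\ell^2}$ of degree not divisible by $\ell^2$, and so on. Thus the $\ell$-adic valuation of $\mu$ is at least $-\sum_aD_{\ell^a}$. Summing over $\ell$ gives $\log\mu\ge-\sum\Lambda(m)D_m$.
\end{proof}

\begin{proposition}\label{covers}
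For every $\epsilon>0$ there is $K$ such that the following holds for every $c$ and all sufficiently large $d$. Let $\bar b\in Q_d$ be nowhere zero with $\df\bar b\le c$, and let $\dd$ be an effective divisor of degree at most $c$ on $\C$. Consider the nowhere zero elements of $Q_d$ congruent to $\bar b$ modulo $\dd$, and let $F$ be an irreducible component of this set through $\bar b$. Then some sequence $\lambda_t\cdot b_t$, with $b_t\in F$ and $\lambda_t\to0^+$, converges to a point $z^vh(z^m)\bar\alpha(z^m)$ with
\[
1/\epsilon\le d/m\le K,\qquad v/m+\deg h+\df\bar\alpha\le\epsilon d/m .
\]
\end{proposition}

\begin{proof}
We have $D=\dim F\ge rd-O(c)$. By B\'ezout's theorem, $\log\deg\overline F=O(d)$, with a constant independent of $c$. Let $V$ be a component of the limit of $\lambda\cdot\overline F$ as $\lambda\to0$. It is an invariant subvariety of $Z_d$, of dimension $D$ and degree at most $\deg\overline F$. Since $\omega_1\cdots\omega_D\ge D!/(N+1)^D$, lemma \ref{cheb} gives, for large $d$,
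\[
\sum_{m\le d}\Lambda(m)D_m\ge rd\log d-O(d).
\]
The points fixed by the $m$-th roots of unity are those of the form $z^vh(z^m)\bar\alpha(z^m)$. By \eqref{strat}, on a fixed stratum of the largest dimension,
\[
rd/m-D_m\ \ge\ rv/m+\tfrac r2\deg h+\df\bar\alpha\ \ge\ 0 .
\]
Mertens' formula $\sum_{m\le d}\Lambda(m)/m=\log d+O(1)$ now gives $\sum_{m\le d}\Lambda(m)(rd/m-D_m)=O(d)$.

Suppose that the required inequality failed for every $m$ between $d/K$ and $\epsilon d$. Then this sum would be at least a constant times $\epsilon d\,(\log(K\epsilon)-O(1))$, which is impossible for large $K$. So $V$ contains a point of the required form. Rotating it, we may take the $\lambda_t$ real.
\end{proof}

\subsection{Producing an isolated base point}

Fix homogeneous polynomial vector fields $\theta_\iota$ of a common degree $a+1$ that span the tangent spaces of $\hat Y\smallsetminus0$. Fix also an integer $c_0$, large in terms of $g$, $l$, $k$ and $a$. An algebraic family $b_t\in Q_d$ over a smooth connected affine curve is \emph{admissible} if
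\begin{equation}\label{adm}
\partial_tb=u\,b+z^{c_0}\Big(u_0\,\partial_zb+\sum_\iota u_\iota\,\theta_\iota(b)\Big)
\end{equation}
with coefficients regular in $(t,z)$.

This is a local condition, and it is automatic away from $z=0$ and the zeros of $b$. Near these points it holds in the following situation: up to a unit, $b=h_0\bar b$ with $h_0$ independent of $t$, and $\bar b$ is nowhere zero and constant modulo $z^{c_0}h_0^a$. Indeed $\theta_\iota(b)=h_0^{a+1}\theta_\iota(\bar b)$. It is enough for this situation to occur after a change of coordinate depending on $t$, provided that at $z=0$ the change is the identity to order $c_0$.

Write $b\to b'$ if $b'$ is a limit of points $\lambda_t\cdot b_t$, where $\lambda_t\to0^+$ and each $b_t$ is joined to $b$ by a chain of admissible families.

\begin{proposition}\label{nucl}
There is $\delta_0$ such that the following holds for every $c$ and all $d\ge d_0(c)$. If $b\in Q_d$ satisfies $\deg\bar b\ge d-c$ and $\df\bar b\le c$, then
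\[
b\to b'\to xz^{d-\delta}(z-1)^\delta
\]
for some $b'\in Q_d$ and some $\delta$ with $1\le\delta\le\delta_0$.
\end{proposition}

\begin{proof}
Write $b=h_0\bar b$, and apply proposition \ref{covers} with the divisor of $z^{c_0}h_0^a$ and a small $\epsilon$. This gives $b\to b'=z^vh(z^m)\bar\alpha(z^m)$, with the same bounds up to a factor $2$. Put $w=1/z$, and regard $\bar\alpha$ as a map $\alpha:\PP^1\to Y$ in the variable $\zeta=w^m$, so that $\alpha(0)=x$. On this line consider the divisor
\[
\dd=[0]+a\operatorname{div}h+(\lceil av/m\rceil+1)[\infty],\qquad\deg\dd=O(\epsilon\deg\alpha).
\]

\emph{Step 1: a smooth model.} The maps that agree with $\alpha$ on $\dd$ have an irreducible component through $\alpha$ of dimension at least $(r-O(\epsilon))\deg\alpha$. Let $\Y$ be a resolution of the variety swept out by their graphs. A general member gives a section $\sigma$ of $\Y$. If $N_\sigma(-\dd)$ is not ample, fix the values at $\deg\dd+1$ general points. The resulting subfamily sweeps out a smaller variety, and we start again.

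After at most $n$ rounds, $N_\sigma(-\dd)$ is ample, of degree at least $(r-O(\epsilon))\deg\alpha$. Let $\Z\to\PP^1$ be the dilatation along $\sigma|_\dd$ of the smooth locus of $\Y\to\PP^1$. Its sections are the sections of $\Y$ that agree with $\sigma$ on $\dd$. Put $y=\sigma(\infty)\in\Z$, and define $G\ni\sigma$ and $\U$ as for proposition \ref{split}. Then $\dim G\ge(r-O(\epsilon))\deg\alpha$.

\emph{Step 2: a compact curve in $\U$.} Compactify the part of $\U$ over $\PP^1\smallsetminus\dd$ to a smooth projective variety $\overline\U$ mapping to $\PP^1\times Y$, with simple normal crossing boundary $D$. Replace $\sigma$ by a general member of $G$. The nearby members meet $D$ only over $\dd$, with constant multiplicities. So $T_\sigma G$ consists of sections of the kernel of the split surjection $\sigma^*T_{\overline\U}(-\log D)\to T_{\PP^1}(-\dd_{\rm red})$, and it generates this kernel generically. Hence
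\[
\dim G\le-(K_{\overline\U/\PP^1}+D)\cdot\sigma+\deg\dd+n .
\]
With $r'$ as in lemma \ref{mmp} and $\epsilon$ small, this gives $(K_{\overline\U/\PP^1}+\frac12D+r'H)\cdot\sigma<0$. By (P), $K_F+\frac12D+r'H$ is not pseudo-effective on a very general fibre $F$.

On the other hand, $F$ maps generically finitely to a subvariety of $Y$. This subvariety contains a generic point of $Y$, because $\sigma$ passes through $x$. So $F$ moves in a dominant family, and $K_F-K_Y|_F$ is effective. Hence $K_F+rH$ is pseudo-effective. Lemma \ref{mmp} gives a free rational curve $R\subset F\smallsetminus D$. Let $\delta=H\cdot R>0$.

\emph{Step 3: splitting.} Proposition \ref{split} now provides a degree $m_0$. The pairs $(\alpha,\dd)$ form a bounded family, since $\deg\alpha\le K$. The model $\Z$, the deformation from $\alpha$ to $\sigma$, and the deformation that splits off $R$ in degree $m_0$ are all algebraic data. They spread out from a very general point of any subvariety of pairs to a dense open subset. By noetherian induction, $m_0$ and $\delta$ are therefore bounded. For large $d$ we have $m\ge m_0+c_0$.

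Consider the pairs $(P,s)$, where $P\in w^m+w\C[w]_{<m_0}$ is unramified over the roots of $h$ and $s$ is a free section of $P^*\Z$. They form a smooth scheme; take the component containing $(w^m,\sigma(w^m))$. To a pair we associate the point $z^vh_P\bar s\in Q_d$, where $h_P$ is monic with divisor $P^*\operatorname{div}h$.

Every curve in this component gives an admissible family. Indeed, near the zeros $P$ varies by a change of coordinate, which at $z=0$ is the identity to order $m-m_0$. After undoing it, the map to $Y$ is constant modulo $P^*\dd$. For the same reason, the deformation from $\alpha$ to $\sigma$ joins $b'$ to these points by admissible families.

By proposition \ref{split}, the closure of the component contains a section with a free tail of degree $\delta$. The tail can be moved along the section. So the closure of the image in $Q_d$ contains $(z-q)^\delta b''$ for a fixed $b''$ and all $q\in\C$. Let $q\to+\infty$ and rescale by $1/q$.
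\end{proof}

\subsection{Holomorphic motions}\label{ss:motion}

The limits produced by proposition \ref{lef} may be badly obstructed. We get around this by using the genericity of the $x_j$. In this subsection and the next, $\beta$ is fixed and constants may depend on it.

\begin{lemma}\label{motion}
There are a ball $B'$ about $0$ in $\prod B_j$ and a continuous map $\Psi:\M_\beta\times B'\to\Hom^\beta(C,Y|W)$, holomorphic in the second variable, such that:
\begin{enumerate}
\item $\Psi(f,0)=f$ and $\Psi(f,\nu)(p_j)=\nu_j$;
\item small natural scales of $f$ are uniformly comparable to those of $\Psi(f,\nu)$;
\item every sequence in $\M_\beta$ has a subsequence along which $\Psi(f,\cdot)$ converges uniformly to a family of marked stable maps whose dual graph and degrees are constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Work over the field of definition. Compactify the smooth locus of $\Hom^\beta(C,Y|W)$ by a simple normal crossing divisor, in such a way that it maps to the space of marked stable maps. We may arrange that the weighted size of the functions in the proof of proposition \ref{lef} is locally comparable to a monomial in the boundary coordinates. The dual graph is constant on each stratum. Over a neighbourhood of the generic point $(x_j)$, all strata are smooth over $Y^k$.

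So the compact fibre is covered by finitely many product charts adapted to the boundary. Each chart provides a holomorphic section through each of its points. We patch these one chart at a time. If the section constructed so far reads $\nu\mapsto(\varphi(f,\nu),\nu)$ in the next chart, replace it by $(\varphi(f,\chi(f)\nu),\nu)$, where $\chi$ is a real cut-off function. The resulting sections preserve the strata, and they change the boundary coordinates by bounded factors.
\end{proof}

Choose small scales $\lambda_j$ at which the bubbles of $f$ lie in fixed bounded sets. Let $\lambda_*$ be the $(k_1+1)$-th largest of them, and put $\mu_j=\min(1,\lambda_*/\lambda_j)$. For a large constant $\varrho$, let $A_j=\{2\varrho<|z_j|<3\varrho\}$, and let $C^\circ$ be the complement of the discs $|z_j|\ge3\varrho$. Consider tuples $u=(u_j)$ of bounded holomorphic maps $\{|z_j|<3\varrho\}\to\C^n$, with the norm $\|u\|=\max_j\mu_j^{-1}\sup|u_j|$.

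On a fixed circle around $p_j$ we have $u_j-u_j(0)=O(\lambda_*\|u\|/\varrho)$. We extend $u_j$ to $C^\circ$, up to a correction of this size, by solving a Cousin problem. We impose the constant value $u_j(0)$ on $S$, and we allow simple poles at $k_1$ other marked points whose scales are at least $\lambda_*/2$. The problem is solvable because $k_1=2g+l$. A partition of unity makes the choice of poles continuous in the scales.

We obtain a holomorphic map $\nu_u:C^\circ\to\C^{nk}$, linear in $u$ and constant on $S$. On $A_j$ it satisfies
\[
|\nu_u-u(0)|=O(\mu_j\|u\|),\qquad|(\nu_u)_j-u_j|=O(\mu_j\|u\|/\varrho),
\]
with constants independent of $\varrho$ and of the scales. For small $u$, define
\[
f_u(\xi)=\Psi(f,\nu_u(\xi))(\xi),\qquad\xi\in C^\circ .
\]
This map is holomorphic, and $f_u|_S\in W$.

Let $\mathsf P_j$ take the part of non-negative degree of a Laurent series in $z_j$ on $A_j$. A map $A_j\to B_j$ extends over the disc around $p_j$, with value $x_j$ at $p_j$, exactly when $\mathsf P_j$ kills it. By lemma \ref{motion}, the map $\Psi(f,\nu)-\nu_j$ is holomorphic on $|z_j|\ge\varrho$, vanishes at $p_j$, and is $O(1/\varrho)$ together with its derivative in $\nu$. Compare $\nu_u$ with the constant $u(0)$. For $\varrho$ large and $\epsilon$ small we get
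\begin{equation}\label{star}
|\mathsf P_jf_u-u_j|\le\epsilon\mu_j/4\qquad\text{for all $j$, whenever }\|u\|<\epsilon .
\end{equation}

\begin{lemma}\label{corr}
Assume \eqref{star}. Let $\mathcal E(u)$ be holomorphic for $\|u\|<\epsilon$, with $\|\mathcal E(u)\|\le\epsilon/4$. Then the system $\mathsf P_jf_u=\mathcal E_j(u)$ has a unique solution with $\|u\|<\epsilon$. The solution depends continuously on the data, and tends to $0$ with $\|\mathcal E(0)\|$.
\end{lemma}

\begin{proof}
The solutions are the fixed points of a holomorphic map from the ball of radius $\epsilon$ into the ball of radius $\epsilon/2$. By the Earle--Hamilton theorem, this map is a uniform contraction for the Carath\'eodory metric.
\end{proof}

\subsection{Moving bubbles and detaching tails}

Fix an index $j$. In this subsection we only consider maps and scales satisfying
\begin{equation}\label{aux}
\text{at least $k_1$ other indices have scale at least }\lambda_j/10 .
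\end{equation}
Then $\mu_j\ge1/10$, and $\mu_{j'}\ge\lambda_j/10$ for all $j'$.

\begin{lemma}\label{move}
For $j'\ne j$, let $K_{j'}$ be a compact set of bubbles vanishing at $0$ to order at most $e-d_{j'}$. Put $d=e-\sum_{j'\ne j}d_{j'}$. Let $b_t$ be a compact path in an admissible family in $Q_d$, starting at $b$, and let $\eta>0$. Consider the maps $f$ with sufficiently small scales, with $b_{j'}(f)\in K_{j'}$, and with $b_j(f)$ sufficiently close to $z^{e-d}b$. They admit a homotopy in $\M_\beta$, continuous in $f$ and the scales, along which $b_j(f)$ stays within $\eta$ of $z^{e-d}b_t$ and the other bubbles move by less than $\eta$.
\end{lemma}

\begin{proof}
It suffices to construct the homotopy for a time $t_0$ which is independent of $\eta$ and of the position on the path, and to check the conclusion in the limit along sequences.

\emph{Lifting to the cone.} The line bundle
\[
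\Psi(f,\nu)^*\mathcal O(-H)\Big((d+2g)p_j+\sum d_{j'}p_{j'}\Big)
\]
has degree $2g$, so it is globally generated. Since the Jacobian is compact, the bundle has a section whose supremum norm is bounded by a fixed multiple of its norm at $p_j$. Such a section has no zero in a fixed neighbourhood of $p_j$. It gives a lift $\hat\Psi(f,\nu):C\smallsetminus\{p_1,\dots,p_k\}\to\hat Y$, which we normalise so that its first coordinate is asymptotic to $x_{j,0}z_j^{d+2g}$. These conditions are convex, so the lift can be chosen continuous in $f$ and holomorphic in small $\nu$.

The lift is uniformly bounded on $C^\circ$. To see this, apply a general linear form, and express its modulus through its zeros and poles. Each pole at $p_{j'}$ can be paired with a zero at distance $O(\lambda_{j'})$, and such a pair contributes a bounded factor. There remain $d+2g$ zeros, each at distance at least a constant times $\lambda_j$ from $p_j$. Paired with the poles at $p_j$, they also contribute bounded factors after normalisation. In the coordinate $z_j$, the map $\hat\Psi(f,0)$ tends to $z^{2g}b$.

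\emph{The flow.} Multiply $z^{2g}b_t$ by a unit on a large disc, equal to $1$ at the initial time. This removes the scalar terms from its equation \eqref{adm}. The graph then evolves under a time-dependent vector field $v_0\partial_z+\sum v_\iota\theta_\iota$, whose coefficients are holomorphic on the disc and vanish at $0$ to order at least $c_0-2ga$.

Each coefficient is a finite sum of terms $z^{v}\psi(z^{v'})$, with $\psi$ holomorphic and $v,v'$ large. Replace each such power $z^v$ by $\lambda_j^vy_v$. In the same way, replace a high power of $z$ times $\partial_z$ by a rescaled vector field on $C\smallsetminus p_j$ that vanishes on $S$ and at the other marked points. We get a vector field near $C^\circ\times\hat Y$. It vanishes over $S$, tends to the original one on the $j$-th bubble, and is $O(\lambda_j^2)$ on the other bubbles.

Let the graph of $\hat\Psi(f,\nu)$ flow for time $t$, and project to $Y$. Zeros of the lift cause no difficulty, because the $\theta_\iota$ are homogeneous and so lift to the blow-up of the vertex. Substituting $\nu=\nu_u(\xi)$, we obtain maps $F_{u,t}:C^\circ\to Y$ with $F_{u,t}|_S\in W$.

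\emph{Closing up.} Put $\mathcal E_{j'}(u)=\mathsf P_{j'}(f_u-F_{u,t})$. This is $O(|t|)$ for $j'=j$, and $O(\lambda_j^2)$ otherwise. For $|t|\le t_0$, lemma \ref{corr} gives a $u$ such that $F_{u,t}$ extends to a member of $\M_\beta$. In the limit, $F_{0,t}$ tends on $A_j$ to $b_t$, which extends over the disc with value $x_j$. So $\|\mathcal E(0)\|\to0$, and hence $u\to0$. By Hurwitz's theorem applied to local lifts, the bubbles converge as claimed.
\end{proof}

\begin{lemma}\label{detach}
Use the natural scales. Consider the maps $f$ with sufficiently small scales and with $b_j(f)$ sufficiently close to $x_jz^{e-\delta}(z-1)^\delta$, where $1\le\delta\le\delta_0$. They admit a homotopy in $\M^+$, which moves the other bubbles arbitrarily little, to a map with a single tail. The tail has degree $\delta$ and is attached at $z_j=1$, and the main component sends $|z_j|\ge1/2$ into $B_j$.
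\end{lemma}

\begin{proof}
Multiply $\lambda_j$ by $10\varrho$, so that the base point is at $q=10\varrho$. The weight $\mu_j$ stays bounded below. In the limit, the component carrying $p_j$ is contracted and has three special points. By lemma \ref{motion} the same holds for $\Psi(f,\nu)$. So, for small $\nu$, the map $\Psi(f,\nu)-\nu_j$ tends to $0$ uniformly on $A_j$ and on $A'=\{\varrho/2<|z-q|<\varrho\}$. In particular \eqref{star} still holds.

Introduce a further unknown $u'$, holomorphic on $|z-q|<\varrho$ with values in the $j$-th factor of $B'$. On this disc put $f'(z)=\Psi(f,u'(z))(z)$. Let $h_1=f_u-\mathsf P_jf_u$ on $A_j$, and let $h_2$ be the principal part of $f'$ on $A'$. Both extend outwards, vanish at $\infty$, and tend to $0$ uniformly.

For $\tau\in(0,1]$, shrink the disc about $q$ by the factor $\tau$, and fill the region between it and $A_j$ with
\[
h_1(z)+h_2\big(q+(z-q)/\tau\big).
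\]
The pieces fit together when $\mathsf P_{j'}f_u=0$ for $j'\ne j$, and
\[
\mathsf P_jf_u=h_2\big(q+(z-q)/\tau\big),\qquad f'-h_2=h_1\big(q+\tau(z-q)\big).
\]
Here $f'-h_2-u'$ tends to $0$ uniformly. As in lemma \ref{corr}, there is a unique small solution $(u,u')$. It is continuous up to $\tau=0$, and tends to $0$ in the limit. For $\tau=1$ the solution is $0$ and gives back $f$. For $\tau=0$ the map $f'$ closes up to a rational curve of degree $\delta$. This curve meets $B_j$, so it is free if $B_j$ was chosen small enough.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of theorem \ref{fg}]
Take $c_1$ from proposition \ref{lef}. Choose constants $e_1,\dots,e_{k-1}\ge c_1$ successively, with
\[
e_j\ge d_0\big(e_1+\dots+e_{j-1}+kc_1\big).
\]
Let $e$ be large, and let $e_k$ be the rest of it. Let $\mathcal T$ be the finite set of tails of degree at most $\delta_0$. We use Ostrand's theorem \cite{Ost65}: a compact $i$-dimensional polyhedron has $k-1$ collections of pairwise disjoint, arbitrarily small closed sets such that each point is missed by at most $i$ collections.

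\emph{Step 1: moving the bubbles.} We treat $j=1,\dots,k-1$ in order. In lemma \ref{move} take $d_{j'}=0$ for $j'<j$ and $d_{j'}=e_{j'}-c_1$ for $j'>j$, and use the current natural scales for these indices. Every point of $K_j$ has the form $z^{e-d}b$, with $b$ as in proposition \ref{nucl}. Apply lemma \ref{move} for each of the two arrows of that proposition, decreasing $\lambda_j$ after each. This moves a neighbourhood of the point into the domain of lemma \ref{detach}. Finitely many such neighbourhoods cover $K_j$.

Each operation disturbs the other bubbles as little as we wish. We fix the tolerances starting from the last operation, including those of step 2. Only then do we use proposition \ref{lef} to represent a given class by a map from an $i$-dimensional complex $\Sigma$.

To ensure \eqref{aux}, triangulate $\Sigma$ so finely that the scales are nearly constant on stars. For a vertex $v$, let $J_v$ be the set of the $k_1$ indices with the largest scales at $v$. Using cut-off functions, we leave the indices in $J_v$ untouched wherever the barycentric coordinate of $v$ is at least $1/(i+1)$. We impose nothing outside the star of $v$. At each point some $J_v$ is then untouched, so \eqref{aux} holds throughout. At most $(i+1)k_1$ indices are restricted at any point.

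Subject to this rule, we perform the $j$-th operation on the sets of the $j$-th Ostrand collection, cutting it off in disjoint neighbourhoods of these sets. At each point of $\Sigma$, more than $i$ indices now lie in the domain of lemma \ref{detach}.

\emph{Step 2: detaching.} Apply lemma \ref{detach} to these indices in turn, again with cut-off functions, stopping each time at a small $\tau>0$. By lemma \ref{motion}(3), a later operation keeps an earlier tail irreducible in the limit and creates no further node. So, as the stopping values tend to $0$, the curves remain in a compact subset of $\mathcal K$. Collars then push the family onto the corresponding faces of $\M^+$. Every member now carries more than $i$ tails, near distinct marked points.

For each $\gamma\in\mathcal T\cap\Pi_j$, fix a short ray from $p_j$ and a continuous family of representatives of $\gamma$ over $B_j$. Let $\M^+_\gamma\subset\M^+$ consist of the curves whose first tail along this ray is the chosen representative, and which map the segment leading to it into $B_j$. On a sufficiently small subset of $\Sigma$, a detached tail is nearly constant, so it can be moved to this standard position. Using Ostrand's theorem again, we reach a family for which $\Sigma$ is covered by subcomplexes mapping to the $\M^+_\gamma$.

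\emph{Step 3: the Koszul complex.} Forgetting the standard tails identifies every intersection of the $\M^+_\gamma$ with $\M^+$ up to homotopy. The inclusions then induce the operators $\gamma$. So the homology of the total cofibre of this cubical diagram has a spectral sequence with
\[
E^2_{pq}=\operatorname{Tor}^{A}_p(H_q(\M),\Q),\qquad A=\Q[\mathcal T].
\]
Restrict to classes of defect at most $c$. By induction on $i$, the terms with $q<i$ vanish for large $e$. Hence $E^2_{0i}=E^\infty_{0i}$ for large $e$. The latter is the image of $H_i(\M_\beta)$ in the homology of the cofibre, which is zero by step 2. So the module has no generators in large degree.
\end{proof}

\begin{corollary}\label{semigroup}
For $Y=X$, the semigroup $\Pi_1$ is finitely generated.
\end{corollary}

\begin{proof}
Take $C=\PP^1$, $S=\varnothing$ and $k=1$, so that \eqref{aux} is empty. After reparametrisation, a based rational curve is its own bubble at an arbitrarily small scale. If its degree is large, then proposition \ref{nucl} and lemmas \ref{move} and \ref{detach} express its component as a product of two tails.
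\end{proof}

\section{The space of morphisms}\label{s5}

\subsection{Removing the thin set}

Let $\tilde U\to U\subset Y$ be a Galois cover, defined over our countable field. Let $\M^*\subset\M$ be the open set on which its pull-back is connected. It is preserved by attaching tails.

\begin{proposition}\label{fgstar}
For $k$ large, theorem \ref{fg} holds with $\M^*$ in place of $\M$.
\end{proposition}

\begin{proof}
We use induction on the order of the Galois group. Fix a point above $x_1$, so that each $f\in\M$ has a well-defined monodromy subgroup. For a proper subgroup $\Gamma$, let $\pi:Y_\Gamma\to Y$ be a resolution, by blow-ups, of the corresponding finite cover. Let $E\ge0$ be exceptional with $-E$ relatively ample.

The support of $E$ lies in that of the ramification divisor $R_\pi$. Choose $\eta>0$ small, so that $\pi^*H-\eta E$ is ample and $r\eta E\le R_\pi/2$. With a multiple of this polarisation, $Y_\Gamma$ is again a target as in subsection \ref{ss:tails}. Its defect is the degree against
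\[
\pi^*(K_Y+rH)+R_\pi-r\eta E .
\]

A map $f$ with monodromy $\Gamma$ has a unique based lift $\tilde f$. Stratify $\M\smallsetminus\M^*$ according to $\Gamma$, the value of $E\cdot\tilde f$, and the position of $\tilde f|_S$ in a smooth stratification of the preimage of $W$. In a limit, $\Gamma$ can only shrink. If it does not, then $E\cdot\tilde f$ can only grow, and it grows strictly if the lifts acquire an exceptional component. Otherwise the lifts converge. So the strata define a filtration of $\M$ by open sets, starting with $\M^*$.

Each stratum is a closed submanifold of the corresponding open set. It is a union of components of spaces $\M^*$ for the target $Y_\Gamma$, and its codimension is $R_\pi\cdot\tilde f+O(1)$. Hence only finitely many strata, and only classes of bounded defect, contribute to $H_{i+1}(\M,\M^*)$.

Represent every tail by a general member. If such a member lifts to $Y_\Gamma$, then its lift moves in a family of the same dimension, so it misses $R_\pi$. The description of limits above then shows that attaching tails preserves the filtration.

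By induction, the homology of a stratum, in the relevant range, is finitely generated over finitely many tails of $Y_\Gamma$. We need only those of defect zero, since the others act nilpotently. These miss $R_\pi$, and attaching them extends the stratum transversally to the boundary of $\mathcal K$. So the Thom isomorphism is compatible with their action. Thus $H_{i+1}(\M,\M^*)$ is finitely generated in bounded defect. The result follows from theorem \ref{fg} and the exact sequence of the pair.
\end{proof}

\subsection{Homology}

From now on $Y=X$. By corollary \ref{semigroup}, the tails of finitely many families generate each $\Pi_j$. Let $\mathcal T$ be the set of all tails of these families at the $x_j$. Choose $U\subset U_0$ such that these families are fibre bundles over $U$. Choose a Galois cover $\tilde U\to U$ that dominates $\tilde U_0$ and trivialises the monodromy on the components of their fibres. This is the cover in theorems \ref{thmA} and \ref{thmB}. It depends only on $X$.

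\begin{lemma}\label{nil}
If $\gamma,\gamma'\in\mathcal T$ belong to the same family, then $\gamma-\gamma'$ is nilpotent on $H_i(\M^*)$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the space of maps $f\in\M^*$ with a finite set of tails from our families, attached at distinct points of $f^{-1}(U)$ outside $S$ and the marked points. The operators act on $H_*(\mathcal N)$, compatibly with smoothing. So it suffices to prove nilpotence there.

The projection $\mathcal N\to\M^*$ is a submersion, and the operators act along its fibres. Its Leray spectral sequence with compact supports has as stalks the homology groups of the fibres $\mathcal N_f$. It is therefore enough to prove nilpotence on $H_q(\mathcal N_f)$, with an exponent independent of $f$.

Since $f\in\M^*$, the tail $\gamma$ can be carried to $\gamma'$ along a path in $f^{-1}(U)$. Decomposing the path, we write $\gamma-\gamma'$ as a sum of at most $\#\mathcal T$ differences, for each of which the path is a simple arc or loop between marked points. So assume that it is simple.

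Take $q+1$ disjoint parallel copies of the path, and a $q$-cycle $\Sigma$ in general position. Each member of the cycle leaves at least one copy free of tails. So $\Sigma$ is covered by subcomplexes $\Sigma_0,\dots,\Sigma_q$ such that over $\Sigma_a$ a new tail can move along the $a$-th copy. This defines a map to $\mathcal N_f$ from
\[
\{(s,\tau)\in\Sigma\times[0,1]^{q+1}:\ \tau_a\in\{0,1\}\text{ unless }s\in\Sigma_a\}.
\]
The chains on this space that are anti-invariant under all $q+1$ reflections form an acyclic complex, as one sees simplex by simplex. The class $(\gamma-\gamma')^{q+1}[\Sigma]$ is the image of such a cycle, so it vanishes.
\end{proof}

\begin{proposition}\label{marked}
Fix $i$, and let $k$ be large. For large $\beta$, the map $H_i(\M^*_\beta)\to H_i(\Map^\beta)$ is an isomorphism.
\end{proposition}

\begin{proof}
By proposition \ref{fgstar}, $\mathsf H=H_i(\M^*)$ is finitely generated over $\Q[\mathcal T]$. Let $I\subset\mathcal T$ be a subset whose classes do not lie in a proper face of $\Eff(X)^\vee$. Let $\gamma$ be the product of all the tails at $x_1$ of the families that meet $I$.

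By lemma \ref{nil}, $\gamma$ is invertible on $\mathsf H[I^{-1}]$. By lemma \ref{complete}, a power of $\gamma$ is complete, and attaching a general member of it sends $\M$ into $\M^*$. Theorem \ref{stable} therefore gives
\[
\mathsf H[I^{-1}]=H_i(\M)[\gamma^{-1},I^{-1}]=H_i(\Map).
\]

The kernel of $\mathsf H\to H_i(\Map)$ is finitely generated. So there is a $q$ such that it is killed by $\prod_{\gamma'\in I}\gamma'^{\,q}$ for every such $I$. If a monomial does not kill a generator of the kernel, then its variables of exponent at least $q$ lie in a proper face. Hence the kernel is supported within a bounded distance of the boundary.

By lemma \ref{mmp}, the classes of $\mathcal T$ span $\Eff(X)^\vee$. In particular they generate a sublattice of finite index. Each $H_i(\Map^\beta)$ is finite-dimensional, so every coset contains a class $\beta_0$ for which our map is surjective. It is then surjective on $\beta_0+\mathbb N\mathcal T$, and these finitely many sets contain all large classes.
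\end{proof}

\begin{proof}[Proof of theorem \ref{thmA}]
We may assume $W$ connected. Take $i+2$ blocks of $k$ marked points, with $k$ large. Let $M\subset\Hom^\beta(C,X|W)^\circ$ be the open set where $H^1(f^*T_X(-S-\sum p_j))=0$. By proposition \ref{nonfree}, the codimension of its complement tends to infinity. The evaluation map $M\to(X^k)^{i+2}$ is smooth. Let $M_a\subset M$ be the locus where the $a$-th block takes its generic value.

We claim that $H^q(M,\bigcup M_a)=0$ for $q<i+2$. The direct image of $\Q$ lies in perverse degrees at least the dimension of $(X^k)^{i+2}$. In general, let $\mathcal F$ on $X^k\times V$ lie in perverse degrees at least $m$, and let $x\in X^k$ be generic. Then $R\mathrm{pr}_{V*}\mathcal F$ and $\mathcal F|_{x\times V}$ lie in perverse degrees at least $m-nk$. The restriction map between them is injective in that degree, by \cite[4.2.6]{BBD}. So its fibre lies in degrees at least $m-nk+1$. Applying this to each block in turn, with generic base change, proves the claim.

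The same vanishing holds for continuous maps, because evaluation is a fibration and the pair formed by $(X^k)^{i+2}$ and its fat wedge is $(i+1)$-connected. Each intersection of the $M_a$ is a space $\M^*_\beta$ minus a subset of large codimension. By proposition \ref{marked}, it has the homology of its topological counterpart up to degree $i+1$. By Mayer--Vietoris, the same holds for $\bigcup M_a$ up to degree $i$, and the theorem follows.
\end{proof}

\subsection{The motivic limit}

\begin{proof}[Proof of theorem \ref{thmB}]
Both sides are additive in $W$, so we may assume that $W$ is smooth and connected. By proposition \ref{nonfree}, we may replace $\Hom^*$ by $\Hom^\circ$. The class $\beta$ has $|H_2(X,\mathbb Z)_{\rm tors}|=|\Br X|$ integral lifts, which index the components of $\Map^\beta(C,X|W)$. Let $M$ be the part of $\Hom^\circ$ corresponding to one of them.

For a variety $V$, put $\chi(V)=\sum(-1)^q[\operatorname{gr}^WH^q(V)]$. Since $M$ is smooth, the Hodge realisation of $\LL^{-\dim M}[M]$ is the dual $\chi(M)^\vee$. Moreover $H^q(M)$ has weights at least $q$. So in weights at most $i$, the class $\chi(M)$ depends only on the cohomology in degrees at most $i$.

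By \cite{CH20}, the Sullivan algebra of a variety $V$ lifts to a commutative dg algebra $\mathcal A(V)$ in direct sums of pure Hodge structures, with cohomology $\operatorname{gr}^WH^*(V)$. The lift is functorial and compatible with products up to coherent homotopy. Let $\mathsf V$ be the space of generators of the minimal model of $\mathcal A(X)$, and let $\mathsf v$ be its Euler characteristic. Then $\chi(X)=\Exp(\mathsf v)$, where $\Exp$ is the plethystic exponential.

Haefliger's model \cite{Hae82} of a component of $\Map(C,X)$ is obtained by applying to $\mathcal A(X)$ the left adjoint of $-\otimes\mathcal A(C)$, and evaluating the generators of degree zero at $\beta$. It is free on $\mathsf V\otimes H_*(C)$, with the $\rho$ generators $\mathsf V^2\otimes H_2(C)$ removed. This construction takes place in Hodge structures. Each generator has weight at least its degree, which is positive, so Euler characteristics converge.

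Take the derived tensor product of this model with $\mathcal A(W)$ over $\mathcal A(X)^{\otimes s}$, where $s=\#|S|$. By Eilenberg--Moore, the result $\mathcal B$ is a model of the corresponding component of $\Map^\beta(C,X|W)$. The bar construction gives
\[
\chi(\mathcal B)=\chi(W)\,\Exp\big((\chi(C)^\vee-s)\mathsf v-\rho\big).
\]
The morphisms $M\times C\to X$ and $M\to W$ induce a map $\mathcal B\to\mathcal A(M)$ of algebras in Hodge structures. By theorem \ref{thmA}, it is an isomorphism on cohomology in a range that tends to infinity. Identifying classes with their realisations, we conclude that
\[
\LL^{-\dim M}[M]\longrightarrow\LL^{-\dim W}[W]\;\Exp\big(([C]-s)\mathsf v^\vee-\rho\big).
\]

A motivic Euler product with constant factors is a power in the sense of power structures \cite[section 2.3]{BDH22}. Since $\Exp(\mathsf v^\vee)=[X]\LL^{-n}$, the product in theorem \ref{thmB} has realisation $\Exp\big(([C]-s)(\mathsf v^\vee-\rho\LL^{-1})\big)$. The quotient of the two exponentials is
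\[
\Exp\big(([C]-s)\LL^{-1}-1\big)^\rho=\Big([J(C)]\,\LL^{-g}(1-\LL^{-1})^{s-1}\Big)^\rho .
\]
Finally $\dim M=-K_X\cdot\beta+n(1-g)-nl+\dim W$, and the formula follows.
\end{proof}

\begin{proof}[Proof of corollary \ref{corC}]
Every component has at least the expected dimension, by deformation theory. By proposition \ref{nonfree}, each one meets $\Hom^\circ$, which is smooth over $W$. So each one dominates $W$ and has the expected dimension. They are counted by theorem \ref{thmA}, applied with $i=0$ to the smooth locus of $W$.
\end{proof}

\end{document}
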